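\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\Cob}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\id}{id}

\title{A vector field criterion for fibering unoriented cobordism classes over spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

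\begin{abstract}
Conner and Floyd asked in 1965 which unoriented cobordism classes contain a fiber bundle over $S^k$. The classical constructions stop at $k=8$. We show that non-bounding bundles exist over spheres of every dimension. In fact, any closed manifold with $17k$ independent vector fields is cobordant to a bundle over $S^k$. Thus the top Stiefel--Whitney classes determine, up to a constant factor, the largest sphere over which a given cobordism class fibers.
\end{abstract}

\section{Introduction}
Consider the unoriented cobordism ring $\NN_*$. A class is said to \emph{fiber} over a manifold $B$ if it contains the total space of a smooth fiber bundle over $B$ with closed, possibly disconnected, fiber. Conner and Floyd \cite{CF} posed the problem of finding the classes that fiber over the sphere $S^k$.

A class in $\NN_n$ fibers over $S^1$ if and only if its Stiefel--Whitney number $w_n$ vanishes \cite{CF}. For $S^2$, the condition is $w_n=0$ when $n$ is even and $w_2w_{n-2}=0$ when $n$ is odd \cite{Brown}. There are partial results for spheres of dimension at most $8$ in \cite{Brown,Stong,OR,Kahn}. For $k>8$, all results known to us are obstructions, see \cite{OR,Kahn,Did}, and it appears to have been open whether any non-zero class fibers over $S^9$. The classical examples are projective bundles. But the Stiefel--Whitney classes of a vector bundle over a $9$-fold suspension vanish \cite{AH}, so a projective bundle over $S^k\times X$ bounds when $k\geq 9$. Surgery theory does produce bundles over all spheres with non-zero Pontryagin numbers, see \cite{Frenck}. Those results are rational, and say nothing about $\NN_*$.

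Let $I_r\subseteq \NN_*$ consist, in degree $n$, of the classes on which all Stiefel--Whitney numbers divisible by some $w_i$ with $i>n-r$ vanish. A manifold with $r$ independent vector fields belongs to $I_r$. The total space of a bundle over $S^k$ belongs to $I_k$, since its tangent bundle is stably isomorphic to the vertical one. Our main result, proved in Sections~\ref{gens} and~\ref{crit}, is a converse:

\begin{thm}\label{main}
For all $k\geq 1$, every class in $I_{17k}$ fibers over $S^k$. In particular, a closed manifold with $17k$ independent vector fields is cobordant to the total space of a smooth fiber bundle over $S^k$.
\end{thm}

So if $r$ is the largest number such that a given non-zero class lies in $I_r$, the class fibers over $S^k$ for all $k\leq r/17$ and for no $k>r$. It also follows that the classes fibering over $S^k$ form a subspace of $\NN_n$ whose codimension is bounded independently of $n$. We do not determine this subspace exactly, and we do not expect $17$ to be optimal. By Example~\ref{wu}, it cannot be replaced by a constant less than $2$.

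The geometric part of the proof occupies Sections~\ref{thin} and~\ref{closing}, where we obtain:

\begin{thm}\label{transfer}
Let $k\geq 2$ and $j=\lfloor 5k/2\rfloor-3$. The total space of any smooth bundle over $(S^2)^j$ with closed fiber is cobordant to the total space of a smooth bundle over $S^k$. Any stable tangential structure extends over the cobordism.
\end{thm}

This settles the existence question for all spheres:

\begin{cor}\label{exist}
Let $k\geq 2$.
\begin{itemize}
\item[(i)] There is a non-bounding closed manifold of dimension at most $10k-12$ which is a smooth fiber bundle over $S^k$.
\item[(ii)] Some power of a class in $\NN_n$ fibers over $S^k$ if and only if the class has even Euler characteristic.
\item[(iii)] If $n\geq 17k$ and $n+1$ is not a power of $2$, then $\NN_n$ contains an indecomposable class that fibers over $S^k$.
\end{itemize}
\end{cor}

Our vector field formulation is motivated by the work of B\"okstedt and Svane \cite{BS} on the cobordism category $\Cob_d$. They interpret $\pi_{r+1}(B\Cob_{n-r})$ as a cobordism group of manifolds with vector fields. For $r<n/2$, they represent each element by a single closed $n$-manifold with $r$ independent vector fields. Their method is to close up morphisms by gluing on reversed ones, and they compare the results by a four-term relation, the chimera relation. A bundle over $S^k$ is a $k$-sphere of closed morphisms, so it defines an element of $\pi_{k+1}(B\Cob_{n-k})$. Theorem~\ref{main} says that the whole image of $\pi_{17k+1}(B\Cob_{n-17k})$ in $\NN_n$ is represented by such spheres.

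Our proof has a similar closing up step for stable framings, where reversal is elementary. It is applied to a decomposition of $(S^2)^{2p+1}$ into two halves, each of which has $p+2$ dimensions to spare. These spare dimensions are then traded for dimensions of the base sphere.

\section{A decomposition of a product of spheres}\label{thin}
Throughout this section and the next, $p\geq 1$ is an integer and
\begin{equation*}
q=p+1,\qquad n=4p+2,\qquad E=(S^2)^{2p+1}.
\end{equation*}
Homology and cohomology have integer coefficients, and corners are rounded when necessary. We are going to prove the following.

\begin{prop}\label{book}
There is a compact manifold $V$ of dimension $3p$ with the following property. Put $Q=V\times D^q$ and $N=Q\times[0,1]$. Then $N$ embeds in $E$ in such a way that $N'=E\setminus\intr N$ admits a diffeomorphism to $Q\times [0,1]$ which is the identity on $Q\times\{0\}\cup\partial Q\times[0,1]$.
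\end{prop}

The proof follows Winkelnkemper's construction of open books \cite{Wink}. What matters here is that the page $Q$ splits off a disk whose dimension is proportional to that of $E$. To achieve this, we take $V$ from an arrangement of affine subspaces.

Fix $0\neq v\in\R^3$. For $s,j\geq 0$, let $U(s,j)\subseteq\R^{3s}$ be the open set of polynomials
\begin{equation*}
\varphi(t)=vt^s+c_{s-1}t^{s-1}+\dots+c_0,\qquad c_i\in\R^3,
\end{equation*}
for which $\varphi(1),\dots,\varphi(j)$ are all non-zero. The directions of these $j$ vectors define a map $\gamma:U(s,j)\to (S^2)^j$. Let $x_i$ be the pullback of the generator of $H^2$ of the $i$th sphere, and write $x_S=\prod_{i\in S}x_i$ for $S\subseteq\{1,\dots,j\}$. The next lemma is an analogue of Hattori's theorem on generic hyperplane arrangements \cite{Hattori}.

\begin{lem}\label{arr}
The space $U(s,j)$ is simply connected, and the classes $x_S$ with $|S|\leq s$ form a basis of its cohomology.
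\end{lem}

\begin{proof}
If $s=0$ or $j=0$, the space is contractible and the claim holds. Otherwise it is the complement of finitely many affine subspaces of codimension $3$, so it is simply connected. We compute the cohomology by induction on $j$.

Let $A=\{\varphi\in U(s,j-1)\mid \varphi(j)=0\}$. This is a submanifold of codimension $3$, closed as a subset, with complement $U(s,j)$. Its normal bundle is trivialized by $\varphi\mapsto\varphi(j)$. Division by $t-j$ identifies $A$ with $U(s-1,j-1)$ and preserves $x_1,\dots,x_{j-1}$ up to sign. Look at the Gysin sequence
\begin{equation*}
\dotsm\to H^i(U(s,j-1))\to H^i(U(s,j))\xrightarrow{\delta}H^{i-2}(A)\to\dotsm.
\end{equation*}
The class $x_j$ restricts to a generator on each normal sphere of $A$. Hence $\delta(x_Sx_j)=\pm x_S|_A$ for $S\subseteq\{1,\dots,j-1\}$. By induction, the classes $x_Sx_j$ with $|S|\leq s-1$ are mapped to a basis of $H^*(A)$. The sequence therefore breaks into short exact sequences, and the claim follows from the induction hypothesis for $U(s,j-1)$.
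\end{proof}

The function $\sum|c_i|^2+\sum|\varphi(i)|^{-2}$ on $U(p,2p+1)$ is proper. It is semialgebraic, so it has only finitely many critical values. Let $V$ be a sublevel set for a level above all of them. This is a compact codimension zero submanifold of $\R^{3p}$ and a deformation retract of $U(p,2p+1)$. By Lemma~\ref{arr}, $V$ is simply connected and
\begin{equation}\label{half}
\gamma^*:H^i(E)\xrightarrow{\ \cong\ } H^i(V)\quad\text{for } i\leq 2p+1,\qquad H^i(V)=0\quad\text{for } i>2p.
\end{equation}
Note that $N=V\times D^q\times[0,1]$ has dimension $3p+q+1=n$.

\begin{lem}\label{emb}
The manifold $N$ is a regular neighborhood of a complex of dimension $2p$. The composition $N\to V\xrightarrow{\gamma}E$ is homotopic to an embedding.
\end{lem}

\begin{proof}
The manifold $Q$ is simply connected, and $\partial Q$ is connected because $q\geq 2$. Hence $\partial N$, which is the double of $Q$, is simply connected. So is $N$, and its homology is free and vanishes above degree $2p$. Since $n\geq 6$, Smale's theorem on minimal handle decompositions \cite{Smale} shows that $N$ is built from handles of index at most $2p$. This gives the first statement.

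The pullback of $TE$ to $N$ is stably trivial of rank $n>2p$, so it is trivial. Since $TN$ is also trivial, the map is covered by a bundle isomorphism. By the immersion theorem for open manifolds \cite{Phillips}, it is homotopic to an immersion. As $2\cdot 2p<n$, general position makes the immersion injective on the $2p$-dimensional spine. It then embeds a neighborhood of the spine, and $N$ can be isotoped into any such neighborhood.
\end{proof}

\begin{proof}[Proof of Proposition \ref{book}]
Embed $N$ as in Lemma~\ref{emb}. Then $N'$ is homotopy equivalent to the complement of a complex of codimension $2p+2\geq 3$ in $E$, so it is simply connected.

Excision and Poincar\'e duality identify the map $H_i(E)\to H_i(E,N')$ with the restriction $H^{n-i}(E)\to H^{n-i}(N)$. By \eqref{half}, this is an isomorphism for $i\geq 2p+1$, and its target is zero for $i\leq 2p+1$. It follows that $H_i(N')\to H_i(E)$ is an isomorphism for $i\leq 2p$ and that $H_i(N')=0$ for $i>2p$.

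For $t=0,1$, the composition $Q\times\{t\}\to N'\to E$ is homotopic to $Q\to V\xrightarrow{\gamma}E$. By \eqref{half} again, $Q\times\{t\}\to N'$ is a homology equivalence of simply connected spaces. Thus $N'$ is an $h$-cobordism from $Q\times\{0\}$ to $Q\times\{1\}$, and the remaining part of its boundary is the product $\partial Q\times[0,1]$. Since $n\geq 6$, the relative $h$-cobordism theorem \cite{Smale} provides the diffeomorphism.
\end{proof}

\section{Closing up to a bundle over a sphere}\label{closing}
Here we derive Theorem~\ref{transfer} from Proposition~\ref{book}. We first build a bundle over the circle whose fiber has a torus factor $T^q$. The translations of the torus are then used to raise the dimension of the base.

Let $X$ be a space. An \emph{$X$-structure} on a manifold will mean a stable framing of the tangent bundle together with a map to $X$. As in \cite{BS}, cobordisms with such structures are regarded as morphisms, and $W\circ W'$ denotes $W$ followed by $W'$.

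\begin{lem}\label{rev}
For each morphism $W$ from $\emptyset$ to $M$, there is a morphism $\overline{W}$ from $M$ to $\emptyset$ with the same underlying manifold such that $W\circ\overline{W}$ bounds a manifold with an $X$-structure.
\end{lem}

\begin{proof}
Give $W\times[0,1]$ the product structure. Its boundary is the double of $W$, and the inward normal induces an $X$-structure on it which restricts to the given one on $W\times\{0\}$. Let $\overline{W}$ be the closure of the complement of $W\times\{0\}$ in the boundary.
\end{proof}

Suppose $W_1,W_2$ are morphisms from $\emptyset$ to $M$ and $W_3,W_4$ are morphisms from $M$ to $\emptyset$. The chimera relation of \cite{BS}, Proposition~6.1, reads
\begin{equation}\label{chimera}
[W_1\circ W_3]+[W_2\circ W_4]=[W_1\circ W_4]+[W_2\circ W_3].
\end{equation}
We need it only for the images of the fundamental classes in $H_*(X)$. There it holds because the fundamental chain of each $W_i$ occurs once on each side.

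\begin{lem}\label{circle}
There are a closed manifold $F$, a smooth bundle $Y\to S^1$ whose fiber over the base point is $F\times T^q$, a stable framing of the vertical tangent bundle, and maps $g:Y\to E$ and $u:Y\to T^q$ such that:
\begin{itemize}
\item[(i)] The map $g$ has degree $\pm1$.
\item[(ii)] On the fiber over the base point, $g$ factors through $F$, the map $u$ is the projection, and the framing is the product of a stable framing of $F$ and the translation invariant framing of $T^q$.
\end{itemize}
\end{lem}

\begin{proof}
Let $N=V\times D^q\times[0,1]\subseteq E$ be as in Proposition~\ref{book}. Give $E$ the $E$-structure consisting of a stable framing and the identity map. Since $N$ deformation retracts onto $V$, we may deform this structure so that on $N$ it is the product of an $E$-structure on $V$ and the standard framing of $D^q\times[0,1]$. Regard $D^q$ as a Euclidean disk in a flat torus $T^q$. The projection $N\to D^q\subseteq T^q$ is null-homotopic, so it extends over $E$. This gives $E$ an $X$-structure, where $X=E\times T^q$.

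View $V$ as a morphism from $\emptyset$ to $\partial V$, and let $F=V\circ\overline{V}$. This is a closed $3p$-manifold with an $E$-structure. Put
\begin{equation*}
Y_0=F\times T^q\times S^1.
\end{equation*}
The structure on $F$, the invariant framing of $T^q\times S^1$, and the projection to $T^q$ define an $X$-structure on $Y_0$. Identify $[0,1]$ with an arc in $S^1$ that misses the base point. Then $N$ is a submanifold of both $Y_0$ and $E$, and the two structures agree on it.

We thus have the morphisms $W_1=Y_0\setminus\intr N$ and $W_2=N'$ from $\emptyset$ to $\partial N$, and $W_3=N$ and $W_4=\overline{W}_2$ from $\partial N$ to $\emptyset$. Define $Y=W_1\circ W_4$ and let $(g,u)$ be its map to $X$. Relation \eqref{chimera} becomes
\begin{equation*}
[Y_0]+[W_2\circ\overline{W}_2]=[Y]+[E].
\end{equation*}
Both terms on the left vanish in $H_n(E)$. Indeed, $Y_0\to E$ factors through $F$, which has dimension less than $n$, and the second manifold bounds. This proves (i).

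By Proposition~\ref{book}, $Y$ arises from $Y_0$ by cutting out $Q\times[0,1]$ and gluing it back. The gluing map is the identity on $Q\times\{0\}\cup\partial Q\times[0,1]$ and some diffeomorphism $\psi$ on $Q\times\{1\}$, which we may take to be the identity near $\partial Q$. Extend $\psi$ by the identity to $F\times T^q$. Then $Y$ is the mapping torus of $\psi$ or its inverse, and so a bundle over $S^1$. The stable framing of $Y$ and the invariant framing of $S^1$ induce a stable framing of the vertical tangent bundle. Nothing has been changed near the fiber over the base point, so (ii) holds.
\end{proof}

It is a familiar principle that multiplication by circles turns pseudoisotopies into isotopies, see e.g.\ \cite{BLR}. The next proof is an elementary version of this which keeps track of the degree.

\begin{prop}\label{dom}
There is a smooth bundle $Z\to S^{q+1}$ such that $Z$ is closed and stably parallelizable and admits a map of degree $\pm 1$ to $E\times T^q$.
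\end{prop}

\begin{proof}
Consider the bundle $Y\times T^q\to S^1\times T^q$, with the vertical framing pulled back from $Y$, and the map
\begin{equation*}
G:Y\times T^q\to E\times T^q,\qquad G(w,c)=(g(w),u(w)+c).
\end{equation*}
This is the homeomorphism $(w,c)\mapsto(w,u(w)+c)$ followed by $g\times\id$, so it has degree $\pm1$.

Over $A=\{*\}\times T^q$, the total space is $F\times T^q\times T^q$. Trivialize it by
\begin{equation*}
\kappa:F\times T^q\times T^q\to F\times T^q,\qquad \kappa(y,x,c)=(y,x+c).
\end{equation*}
By Lemma~\ref{circle} (ii), both $G$ and the vertical framing are pulled back along $\kappa$ over $A$. Identify points with the same image under $\kappa$. The result is a bundle $\pi:\widehat{Y}\to B$ over $B=(S^1\times T^q)/A$ with structure group $\Diff(F\times T^q)$. It has a stable vertical framing, and $G$ descends to a map $\widehat{G}:\widehat{Y}\to E\times T^q$.

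Let $\mu$ be a generator of the top cohomology of $E\times T^q$. Integration along the fiber is natural, and the quotient map $S^1\times T^q\to B$ is an isomorphism on $H^{q+1}$. Since $G$ has degree $\pm 1$, the class $\pi_!\widehat{G}^*\mu$ generates $H^{q+1}(B)\cong\Z$.

Now $B\simeq S^1\vee\Sigma T^q$, and the suspension of a torus is homotopy equivalent to a wedge of spheres. Hence there is a map $S^{q+1}\to B$ which is an isomorphism on $H^{q+1}$. Let $Z$ be a smooth model of the pullback of $\widehat{Y}$ along this map. Its vertical tangent bundle is stably trivial, and therefore so is $TZ$. By naturality once more, $Z\to\widehat{Y}\to E\times T^q$ has degree $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
For $k=2$, we simply project $(S^2)^2$ onto one factor. Let $k\geq 3$ and take $p=k-2$. Then Proposition~\ref{dom} gives a bundle $Z\to S^k$ and a map of degree $\pm1$ from $Z$ to $(S^2)^{2k-3}\times T^{k-1}$. If $k$ is even, multiply both manifolds by $S^1$. Composing with degree one maps $T^2\to S^2$, we obtain a map $\zeta:Z\to P=(S^2)^j$ of degree $\pm1$, since $j=2k-3+\lfloor k/2\rfloor$.

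Choose a stable framing of $Z$, and frame each factor of $P$ as the boundary of a disk. We compare $[Z,\zeta]$ and $[P,\id]$ in the framed cobordism group $\pi_{2j}^s(P_+)$. Let $\rho_i:P\to P$ replace the $i$th coordinate by the base point. Stably, $P_+\simeq (S^0\vee S^2)^{\wedge j}$, and
\begin{equation*}
\Pi=(1-\rho_{1*})\dotsm(1-\rho_{j*})
\end{equation*}
is the projection onto the summand $\pi^s_{2j}(S^{2j})\cong\Z$. Its value on a class is therefore determined by the degree. Moreover, $\rho_{i*}[P,\id]=0$, because $\rho_i$ extends over the manifold obtained by filling in the $i$th sphere. Hence
\begin{equation*}
[P,\id]=\Pi[P,\id]=\pm\Pi[Z,\zeta].
\end{equation*}
The right hand side is represented by a disjoint union $Z'$ of copies of $Z$, which is again a bundle over $S^k$. So there is a stably framed cobordism $C$ from $P$ to $Z'$ with a smooth map $C\to P$ extending the identity.

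Given a bundle $M\to P$, the pullback $C\times_PM$ is a cobordism from $M$ to $Z'\times_PM$. The latter is a bundle over $Z'$, and hence over $S^k$. Since the framing of $C$ extends that of $P$, the stable tangent bundle of $C\times_PM$ is pulled back from $M$. Thus stable tangential structures extend.
\end{proof}

\begin{rem}
Spheres are the hardest bases, by an observation going back to \cite{Burdick,Stong}. Let $M\to S^k$ be a bundle with fiber $F_0$. After adding $S^k\times F_0$, we may assume that the fiber bounds. If $B$ is a closed connected $k$-manifold, the collapse map $B\to S^k$ is cobordant to the disjoint union of the identity and a constant map on $B$. So the pullback of $M$ to $B$ is cobordant to $M$. In Theorem~\ref{main}, $S^k$ may therefore be replaced by $B$.
\end{rem}

\section{Generators that fiber over products of $2$-spheres}\label{gens}
To apply Theorem~\ref{transfer}, we need a supply of bundles over $(S^2)^j$. Let $K_j\subseteq \NN_*$ be the homogeneous ideal of classes that fiber over $(S^2)^j$. Projections and products show that
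\begin{equation*}
K_{j+1}\subseteq K_j,\qquad K_iK_j\subseteq K_{i+j}.
\end{equation*}
From now on, cohomology has coefficients in $\F$, and $n$ denotes an arbitrary dimension.

Let $R=\F[b_1,b_2,\dots]$ with $b_i$ of degree $i$, and set
\begin{equation*}
f(x)=1+b_1x+b_2x^2+\dotsm,\qquad h(x)=\frac{f(x)}{x}=x^{-1}+b_1+b_2x+\dotsm.
\end{equation*}
To a closed manifold $M$ with $w(M)=\prod(1+x_i)$, associate
\begin{equation*}
\Big\langle\prod_i f(x_i),[M]\Big\rangle=\sum_\omega s_\omega[M]\,b_\omega\in R.
\end{equation*}
Here $\omega=(i_1,\dots,i_l)$ runs through the partitions of $\dim M$, $b_\omega=b_{i_1}\dotsm b_{i_l}$, and $s_\omega$ is the monomial symmetric function in the $x_i$. By Thom \cite{Thom}, this embeds $\NN_*$ as a subring of $R$. Furthermore, $\NN_*$ is the polynomial ring on any family of classes $y_n\in \NN_n$, $n\neq 2^i-1$, such that the monomial $b_n$ occurs in $y_n$.

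\begin{defi}
Let $\lambda$ be an indeterminate of degree $1$. The \emph{shift} $\sigma$ is the ring automorphism of $R[\lambda]$ that takes $b_1$ to $b_1+\lambda$ and fixes $\lambda,b_2,b_3,\dots$.
\end{defi}

The shift is an involution. Applied to coefficients, it takes $h$ to $h+\lambda$ and fixes the derivative $h'$. The aim of this section is:

\begin{prop}\label{gen}
The shift preserves $\NN_*[\lambda]$. There are polynomial generators $y_n$ of $\NN_*$ such that:
\begin{itemize}
\item[(i)] $\sigma(y_2)=y_2+\lambda^2$.
\item[(ii)] $\sigma(y_5^2)\in K_2[\lambda]$.
\item[(iii)] $\sigma(y_n)\in K_{\lceil 2n/13\rceil}[\lambda]$ for $n\neq 2,5$.
\end{itemize}
\end{prop}

As in \cite{CF,Brown,Stong}, the generators will be projective bundles. We compute their classes by residues, following Quillen \cite{Quillen}. For integers $\alpha,l,\beta,m,e\geq0$, define
\begin{equation*}
\langle\alpha,l;\beta,m;e\rangle=\Res_a\Res_x\; h'(x)^\alpha h(x)^l\,h'(a)^\beta h(a)^m\,h(x+a)^e.
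\end{equation*}
This means the coefficient of $x^{-1}a^{-1}$, where $h(x+a)$ is expanded as a power series in $a$ whose coefficients are Laurent series in $x$. It is an element of $R$ of degree $2\alpha+l+2\beta+m+e-2$.

\begin{lem}\label{tower}
The element $z=\langle\alpha,l;\beta,m;e\rangle$ lies in $\NN_*$, and $z^2\in K_{\alpha+\beta}$. If $\alpha$ and $\beta$ are even, then $z\in K_{(\alpha+\beta)/2}$.
\end{lem}

\begin{proof}
Let $\xi$ be a vector bundle of rank $r$ with $w(\xi)=\prod(1+a_i)$. Let $\pi:\R P(\xi)\to B$ be its projective bundle, and $x$ the first Stiefel--Whitney class of the tautological line bundle. The vertical tangent bundle has total class $\prod(1+x+a_i)$, and $\pi_!(x^{r-1+i})$ is the degree $i$ part of $w(\xi)^{-1}$. Hence, for any power series $\Phi$,
\begin{equation}\label{res}
\pi_!\Big(\Phi(x)\prod_if(x+a_i)\Big)=\Res_x\;\Phi(x)\prod_ih(x+a_i),
\end{equation}
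with the right hand side expanded in powers of the $a_i$. If $r=0$, then $\R P(\xi)$ is empty and both sides are zero.

Let $L_i$ and $L_i'$ be the M\"obius bundles over the factors of $T^\beta$ and $T^\alpha$, respectively. Form
\begin{align*}
M_1&=\R P(L_1\oplus\dots\oplus L_\beta\oplus\R^m)\to T^\beta,\\
M_2&=\R P(L_1'\oplus\dots\oplus L'_\alpha\oplus\R^l\oplus H^{\oplus e})\to T^\alpha\times M_1,
\end{align*}
where $H$ is the tautological line bundle over $M_1$, and put $a=w_1(H)$. If $\iota$ generates $H^1(S^1)$, a M\"obius bundle contributes the factor $h(x+\iota)=h(x)+h'(x)\iota$ to \eqref{res}. Integration over the circle leaves $h'(x)$. Two applications of \eqref{res} now give $[M_2]=z$.

Next, let $\iota$ generate $H^2(S^2)$. The Hopf bundle over $S^2$, regarded as a real plane bundle, has $a_1+a_2=0$ and $a_1a_2=\iota$. It contributes
\begin{equation*}
h(x+a_1)h(x+a_2)=h(x)^2+h'(x)^2\iota.
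\end{equation*}
So if $\alpha$ and $\beta$ are even, we may replace each pair of circles by a $2$-sphere, and the two M\"obius bundles by the Hopf bundle, without changing the class. This shows $z\in K_{(\alpha+\beta)/2}$.

Finally, carry out the construction of $M_2$ with $\C P^1$ in place of $S^1=\R P^1$ and with complex projective bundles. The mod $2$ Chern classes satisfy the same formulas with degrees doubled. A complex line bundle with mod $2$ Chern class $c$ contributes $1+\sum b_i^2c^i$ in place of $f$. The resulting bundle over $(S^2)^{\alpha+\beta}$ therefore represents the polynomial $z$ with each $b_i$ replaced by $b_i^2$, and this is $z^2$.
\end{proof}

\begin{lem}\label{indec}
Let $0\leq d<n$, and write $n-d=2\alpha+l$ and $d+1=2\beta+m$. Assume that $\alpha$ and $\beta$ are even or that $n$ is odd. Then $\langle\alpha,l;\beta,m;1\rangle$ has degree $n$, and its coefficient of $b_n$ is
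\begin{equation*}
n-d+\binom{n-1}{d}\mod 2.
\end{equation*}
\end{lem}

\begin{proof}
We may set $b_i=0$ for $i\neq n$ and $b_n^2=0$. Then $h=x^{-1}(1+b_nx^n)$, so $h^2=x^{-2}$ and $h'=x^{-2}+(n-1)b_nx^{n-2}$. Thus $(h')^2=h^4$, and $h'=h^2$ if $n$ is odd. In either case, the element becomes the residue of $h(x)^{n-d}h(a)^{d+1}h(x+a)$. Its coefficient of $b_n$ is
\begin{equation*}
\Res_a\Res_x\;\frac{(n-d)x^n+(d+1)a^n+(x+a)^n}{x^{n-d}\,a^{d+1}\,(x+a)}.
\end{equation*}
The three terms contribute $n-d$, $0$, and $\binom{n-1}{d}$, respectively.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gen}]
For each $n\neq 2^i-1$, choose $d$ as follows. If $n$ is even, let $d=0$. If $n=9$, let $d=4$. For the other odd $n$, write $n+1=2^s(2t+1)$ with $s,t\geq1$, and let $d=2^s$. The coefficient in Lemma~\ref{indec} is $n+1$ in the first case and $5+70$ in the second. In the third case, $n-d$ is odd, while $\binom{n-1}{d}$ is even because $2^s$ does not occur in the binary expansion of $n-1=2^{s+1}t+2^s-2$. So the coefficient is always odd.

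We may therefore take as generators $y_5=\langle1,1;1,1;1\rangle$ and, for $n\neq5$, the classes $y_n=\langle\alpha,l;\beta,m;1\rangle$ of Lemma~\ref{indec} with
\begin{equation*}
\alpha=2\Big\lfloor\frac{n-d}{4}\Big\rfloor,\qquad\beta=2\Big\lfloor\frac{d+1}{4}\Big\rfloor.
\end{equation*}
In particular,
\begin{equation}\label{low}
y_2=\Res_xh^3=b_2+b_1^2,\qquad y_4=\Res_x(h')^2h=b_4+b_2^2,
\end{equation}
and (i) follows.

Since $\sigma$ takes $h$ to $h+\lambda$ and fixes $h'$, the binomial formula expresses $\sigma\langle\alpha,l;\beta,m;e\rangle$ as an $\F[\lambda]$-linear combination of elements $\langle\alpha,l';\beta,m';e'\rangle$ with the same $\alpha$ and $\beta$. By Lemma~\ref{tower}, all $\sigma(y_n)$ lie in $\NN_*[\lambda]$, so $\sigma$ preserves this ring. The same lemma gives (ii), since squaring is additive. For $n\neq5$ it gives $\sigma(y_n)\in K_{j_n}[\lambda]$, where
\begin{equation*}
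j_n=\Big\lfloor\frac{n-d}{4}\Big\rfloor+\Big\lfloor\frac{d+1}{4}\Big\rfloor.
\end{equation*}
For even $n\geq4$, we have $j_n=\lfloor n/4\rfloor\geq n/6$. Moreover, $j_9=j_{11}=2$. For odd $n\geq 13$, we have $j_n\geq(n-5)/4$. In all cases $j_n\geq 2n/13$, which proves (iii).
\end{proof}

\section{The vector field criterion}\label{crit}
We now connect the generators with the top Stiefel--Whitney classes. Together with Theorem~\ref{transfer}, the following result will imply Theorem~\ref{main}.

\begin{thm}\label{alg}
For $r\geq4$, we have $I_r\subseteq K_j$ with $j=\lceil 2(r-4)/13\rceil$.
\end{thm}

The difficulty is that a class in $I_r$ may involve monomials consisting almost entirely of powers of $y_2$, which has odd Euler characteristic. The shift will be used to eliminate $y_2$. By Proposition~\ref{gen}, each $z\in\NN_n$ has an expansion
\begin{equation}\label{expand}
\sigma(z)=\sum_{m=0}^n\lambda^{n-m}z_m,\qquad z_m\in\NN_m.
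\end{equation}

\begin{lem}\label{vanish}
If $r\geq1$ and $z\in I_r$, then $z_m=0$ for all $m\leq r$.
\end{lem}

\begin{proof}
If $r>n$, then $z=0$, so assume $r\leq n$. Let $\eps:R\to\F[b_2,b_3,\dots]$ be the homomorphism that sets $b_1=0$. Then $\eps(y_i)$ is $b_i$ plus a polynomial in $b_2,\dots,b_{i-1}$. These elements are algebraically independent, so $\eps$ is injective on $\NN_*$.

Setting $b_1=0$ in $\sigma(z)$ yields the polynomial $z$ with $b_1$ replaced by $\lambda$. By \eqref{expand}, $\eps(z_m)$ is therefore the coefficient of $b_1^{n-m}$ in $z$. Its coefficients are the numbers $s_\omega[z]$ for the partitions $\omega$ of $n$ with exactly $n-m$ parts equal to $1$. Such a partition has $n$ parts if $m=0$, and at least $n-m+1$ parts otherwise. For $m\leq r$, it thus has more than $n-r$ parts. Then $s_\omega$ vanishes on $BO(n-r)$, so it belongs to the ideal generated by the $w_i$ with $i>n-r$. Hence $\eps(z_m)=0$, and $z_m=0$.
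\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
Let $z\in I_r$ have degree $n$. Apply the involution $\sigma$ to \eqref{expand}. By Lemma~\ref{vanish},
\begin{equation}\label{back}
z=\sum_{m>r}\lambda^{n-m}\sigma(z_m)\quad\text{in }\NN_*[\lambda].
\end{equation}
We pass to the quotient ring
\begin{equation*}
\Lambda=\NN_*[\lambda]/(\lambda^2+y_2)=\NN_*\oplus\lambda\NN_*.
\end{equation*}
Let $y$ be a monomial of degree $m>r$ in the generators of Proposition~\ref{gen}. If $y_2$ divides $y$, then $\sigma(y)=0$ in $\Lambda$ by part (i) of that proposition. Otherwise, apart from at most one factor $y_5$, the monomial is a product of factors $y_5^2$ and $y_i$ with $i\neq2,5$. Parts (ii) and (iii) then show that $\sigma(y)\in K_{j'}[\lambda]$ for an integer $j'\geq 2(m-5)/13$, and $j'\geq j$.

Thus every $\sigma(z_m)$ in \eqref{back} maps into $K_j\oplus\lambda K_j\subseteq\Lambda$. This is an ideal, so it contains $z$. Since $z$ lies in the first summand of $\Lambda$, we conclude that $z\in K_j$.
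\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $k=1$ is contained in \cite{CF}. For $k\geq2$, Theorem~\ref{alg} gives $I_{17k}\subseteq K_j$ with
\begin{equation*}
j\geq\frac{34k-8}{13}\geq\frac{5k}{2}-3.
\end{equation*}
By Theorem~\ref{transfer}, these classes fiber over $S^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exist}]
Let $j=\lfloor5k/2\rfloor-3$, so that all classes in $K_j$ fiber over $S^k$. Setting $\lambda=0$ in Proposition~\ref{gen} shows that $y_5^2\in K_2$ and that $y_n\in K_{\lceil2n/13\rceil}$ for $n\neq2,5$.

In particular, $y_4^j\in K_j$. This class is non-zero and has degree $4j\leq10k-12$, which proves (i). If $n\geq17k$, then $y_n\in K_j$, which proves (iii).

A bundle over a sphere has even Euler characteristic, so the condition in (ii) is necessary. For the same reason, all $y_n$ with $n\geq4$ have even Euler characteristic, whereas that of $y_2=[\R P^2]$ is odd. A homogeneous class $z$ with even Euler characteristic therefore lies in the ideal $(y_4,y_5,y_6,\dots)$. Then $z^2\in K_1$, and $z^{2j}\in K_j$.
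\end{proof}

\begin{rem}
By \eqref{low}, the class used in (i) is $([\R P^4]+[\R P^2\times\R P^2])^j$. The proof of Lemma~\ref{tower} represents $y_4^2$ by a complex manifold fibering over $(S^2)^2$. By the last statement of Theorem~\ref{transfer}, there are thus bundles over every sphere whose total spaces are stably almost complex, hence orientable, and non-zero in $\NN_*$.
\end{rem}

The final example shows that some constant factor is needed in Theorem~\ref{main}. That membership of $I_k$ is not sufficient was already known, see \cite{Brown,OR,Kahn}, and we claim no novelty for the obstruction used here.

\begin{ex}\label{wu}
The $5$-manifold $W=SU(3)/SO(3)$ has as cohomology the exterior algebra on $w_2$ and $w_3=\Sq^1w_2$. Its total Stiefel--Whitney class is $1+w_2+w_3$, and its total Wu class is $1+w_2$. The power $W^i$ has no Stiefel--Whitney classes above degree $3i$, so it lies in $I_{2i}$. Its Wu class $v_{2i}$ is $w_2\times\dots\times w_2$, and $\Sq^iv_{2i}=w_3\times\dots\times w_3$. Hence the Stiefel--Whitney number $v_{2i}\Sq^iv_{2i}$ of $W^i$ is non-zero.

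Suppose $M$ has dimension $5i$ and is a bundle over $S^{i+1}$. The fiber $F_0$ has dimension $4i-1$, so $v_{2i}(F_0)=0$. Now $M$ is the union of two copies of $F_0\times D^{i+1}$, and both $v_{2i}(M)$ and $\Sq^iv_{2i}(M)$ vanish on each of them. Their product is then zero. So for every $k\geq2$, the class of $W^{k-1}$ lies in $I_{2k-2}$ but does not fiber over $S^k$.
\end{ex}

\end{document}
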